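# Good Wild Harmonic Bundles on Compact Kähler Manifolds and Nef and Big Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Mochizuki's Kobayashi–Hitchin correspondence for good wild harmonic bundles from projective manifolds to compact Kähler manifolds, for every $\lambda$. We also determine exactly which nef and big classes can serve as the polarization. This answers a question recorded by Mochizuki.

## 1 Introduction

Let $X$ be a compact connected Kähler manifold of dimension $n\ge2$, with a Kähler form $\omega$ and a simple normal crossing hypersurface $H$. Let $\alpha\in H^{1,1}(X,\mathbb R)$ be nef and big. Denote by $N_\alpha$ the union of the prime divisors $D$ such that
$$[D]\cdot[\omega]\cdot\alpha^{n-2}=0 .$$
There are finitely many such divisors (Section 6.1), and they do not depend on $\omega$. There are none if $\alpha$ is Kähler, or if $n=2$.

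**Theorem 1.1.** *Suppose $N_\alpha=\varnothing$. For every $\lambda\in\mathbb C$, prolongation by growth order is an equivalence between the following objects:*

- *Good wild harmonic bundles on $(X,H)$.*
- *$\mu_\alpha$-polystable good filtered $\lambda$-flat bundles $(\mathcal P_*\mathcal V,\mathbb D)$ on $(X,H)$ with*
$$c_1(\mathcal P_*\mathcal V)\,\alpha^{n-1}=0,\qquad \operatorname{ch}_2(\mathcal P_*\mathcal V)\,\alpha^{n-2}=0.\tag{1.1}$$

*If $N_\alpha\neq\varnothing$, the equivalence fails for $\lambda=0$. If $N_\alpha$ contains a component of $H$, it fails for every $\lambda$.*

For an arbitrary nef and big class, we prove the Bogomolov–Gieseker inequality and construct the pluri-harmonic metric outside $N_\alpha$ (Theorem 2.2).

### 1.1 The projective case

For $H=\varnothing$ and a Kähler class, the correspondence comes from the work of Corlette, Donaldson, Hitchin, Simpson and Uhlenbeck–Yau. On punctured curves it is due to Simpson [S90] in the tame case, and to Sabbah [Sa] and Biquard–Boalch [BB] in the wild case. Mochizuki [M06, M09, M11, M21] established it in all dimensions for projective $X$ and ample $\alpha$; this is [M21, Theorem 1.1]. His proof depends on restriction to ample curves and surfaces.

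### 1.2 The Kähler case

Biquard [Bi] treated logarithmic poles along a smooth divisor, and Li [Li] treated parabolic bundles without a Higgs field. The closest result to ours is that of Jiang and Li [JL26]. They prove the inequality and the existence theorem for $\lambda=0$, logarithmic poles and a Kähler class. We remove these three restrictions. They also allow reflexive parabolic sheaves, whereas we consider only filtered bundles, as in [M21].

### 1.3 Nef and big classes

Without a Higgs field, the inequality for parabolic sheaves and nef and big classes is proved in [JL25]. Jinnouchi [Ji] constructed Hermitian–Einstein metrics on vector bundles for such classes. In the equality case he obtained projective flatness on the ample locus.

A referee's question in [M21, Section 2.8] asks whether the wild correspondence persists for a nef and big line bundle $L$ carrying a positive current which is a Kähler form of at most Poincaré growth on $X\setminus H$. In that situation $N_\alpha\subset H$, because $L$ is big on every other prime divisor. So a pluri-harmonic metric always exists on $X\setminus H$, and the full correspondence holds exactly when $N_\alpha=\varnothing$. It fails, for instance, for the pull back of $\mathcal O(1)$ to the blow-up of $\mathbb P^3$ at a point, with $H$ the exceptional divisor.

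## 2 Good filtered $\lambda$-flat bundles and wild harmonic bundles

We use the definitions of [M21, Section 2]. Let $H_i$ be the irreducible components of $H$. In local coordinates, $H=\{z_1\cdots z_\ell=0\}$.

### 2.1 Filtered bundles

Let $\mathcal V$ be a locally free $\mathcal O_X(*H)$-module of rank $r$, and put $E=\mathcal V|_{X\setminus H}$. A filtered bundle $\mathcal P_*\mathcal V$ is a family of lattices which locally has a *compatible frame* $(v_a)$ with weights $b(v_a)\in\mathbb R^\ell$, meaning that
$$\mathcal P_b\mathcal V=\bigoplus_a\mathcal O\cdot\prod_i z_i^{-\lfloor b_i-b_i(v_a)\rfloor}v_a .$$
The numbers in $b_i(v_a)+\mathbb Z$ are the weights along $H_i$.

For $b\in(-1,0]$, let ${}^i\mathrm{Gr}_b$ be the graded piece of $\mathcal P_0\mathcal V|_{H_i}$, of rank $r_{i,b}$. Let $r_{C,b,c}$ be the ranks of the bigraded pieces on a component $C$ of $H_i\cap H_j$. With $\iota_i:H_i\to X$ the inclusion, $c_1(\mathcal P_*\mathcal V)=c_1(\mathcal P_0\mathcal V)-\sum b\,r_{i,b}[H_i]$ and
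$$\operatorname{ch}_2(\mathcal P_*\mathcal V)=\operatorname{ch}_2(\mathcal P_0\mathcal V)-\sum_{i,b} b\,\iota_{i*}c_1({}^i\mathrm{Gr}_b)+\frac12\sum_{i,b} b^2r_{i,b}[H_i]^2+\frac12\sum_{i\ne j}\sum_{C,b,c}bc\,r_{C,b,c}[C].\tag{2.1}$$

Let $\mathbb D$ be a flat $\lambda$-connection on $\mathcal V$. The slope is $\mu_\alpha=c_1\cdot\alpha^{n-1}/\operatorname{rank}$. Stability is tested on saturated $\mathbb D$-invariant subsheaves with the induced filtration. Polystable means a direct sum of stable objects of equal slope.

### 2.2 Goodness

A finite set $\mathcal I\subset\mathcal O(*H)_P/\mathcal O_P$ is *good* if its non-zero elements and differences have the form $z^{-m}\cdot(\text{unit})$ with $m\in\mathbb Z_{\ge0}^\ell$, and the exponents of the differences are totally ordered. We fix lifts of its elements.

The pair $(\mathcal P_*\mathcal V,\mathbb D)$ is *unramifiedly good* at $P$ if its formal completion is a direct sum, indexed by a good set $\mathcal I$, such that $\mathbb D-d\mathfrak a$ is logarithmic on all lattices of the summand $\mathfrak a$. We write $\hat\pi_{\mathfrak a}$ for the projections. The pair is *good* if this holds locally after a ramified covering.

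We recall the following from [M21, Section 3.5] and [M11, Section 2.5.2].

- It suffices to take $r!$-th roots of $z_1,\dots,z_\ell$. We call this covering a *root chart*.
- On a root chart, the graded pieces along $H_i$ carry a canonical holomorphic endomorphism $\operatorname{Res}_i$, formally the residue of $\mathbb D-\sum d\mathfrak a\,\hat\pi_{\mathfrak a}$.

The eigenvalues of $\operatorname{Res}_i$ are constant, since its characteristic polynomial descends to the compact manifold $H_i$.

### 2.3 Wild harmonic bundles

Put $q=1+|\lambda|^2$. On $E$ write $\mathbb D=d''+d'$. For a Hermitian metric $h$, let $d''+\delta'$ be the Chern connection and $R(h)$ its curvature. Set $\vartheta=d'-\lambda\delta'$ and $\mathbb D^\star=\delta'-\bar\lambda d''+\vartheta^\dagger$. Since $d''\vartheta=-\lambda R(h)$,
$$G(h):=[\mathbb D,\mathbb D^\star]=\delta'\vartheta+\bigl(qR(h)+[\vartheta,\vartheta^\dagger]\bigr)+(\delta'\vartheta)^\dagger .\tag{2.2}$$
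This holds for any holomorphic $\lambda$-connection, flat or not.

For flat $\mathbb D$, the metric is *pluri-harmonic* if $G(h)=0$. The associated Higgs field is then $\theta=\vartheta/q$. Let $\omega_{\log}$ be the local flat metric $\sum_{i\le\ell}|dz_i/z_i|^2+\sum_{i>\ell}|dz_i|^2$. The harmonic bundle is *good wild* if, locally on a ramified covering, the Higgs bundle is a direct sum indexed by a good set, and the eigenvalues of $\theta-d\mathfrak a$ on the summand $\mathfrak a$ are $\omega_{\log}$-bounded.

Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Let $\sigma_D$ be the canonical section of $\mathcal O(D)$, with a smooth norm scaled to be small. Set
$$\tau=1+\sum_i\log\bigl(-\log|\sigma_{H_i}|^2\bigr),\qquad \omega_P=\omega-dd^c\tau .$$
Then $\omega_P$ is a Kähler form of Poincaré type. The forms $d\tau$ and $dd^c\tau$ are $\omega_P$-bounded, and $\int\tau^p\omega_P^n<\infty$ for all $p$.

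A compatible frame defines a diagonal metric with $|v_a|=\prod|z_i|^{-b_i(v_a)}$. Glue these by a partition of unity to obtain $h_{\rm st}$. We call $h$ *log-adapted* if $|\log(h_{\rm st}^{-1}h)|=O(\tau)$. The prolongation $\mathcal P^h_*E$ by growth order then equals $\mathcal P_*\mathcal V$.

The following local result is [M11, Theorem 7.4.3] together with the weak norm estimate for acceptable bundles [M11, Sections 7.2 and 21.3].

**Theorem 2.1 (Mochizuki).** *If $(E,\mathbb D,h)$ is good wild, then $(\mathcal P^h_*E,\mathbb D)$ is a good filtered $\lambda$-flat bundle, and $h$ is log-adapted to it.*

### 2.4 Main existence theorem

**Theorem 2.2.** *Let $\alpha$ be nef and big, and let $(\mathcal P_*\mathcal V,\mathbb D)$ be a $\mu_\alpha$-polystable good filtered $\lambda$-flat bundle of rank $r$.*

1. *We have $\operatorname{ch}_2(\mathcal P_*\mathcal V)\,\alpha^{n-2}\le \frac1{2r}c_1(\mathcal P_*\mathcal V)^2\alpha^{n-2}$.*
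2. *If (1.1) holds, there is a pluri-harmonic metric $h$ on $X\setminus(H\cup N_\alpha)$ which is good wild along $H\setminus N_\alpha$ and satisfies*
$$|\log(h_{\rm st}^{-1}h)|\le C\tau-C\sum_{D\subset N_\alpha}\log|\sigma_D| .$$
*In particular, $\mathcal P^h_*E=\mathcal P_*\mathcal V$ on $X\setminus N_\alpha$.*

**Outline of the proof.** Mochizuki refines the filtration by the nilpotent parts of the residues and perturbs the weights. Jiang and Li do this with kernel filtrations and then resolve the resulting sheaves. We also use kernel filtrations, but record them by powers of logarithms, leaving the weights and $X$ unchanged.

We embed $E$ locally into model bundles of bounded curvature and absorb the second fundamental form into a complete Kähler metric (Section 4). Section 5 proves the Chern–Weil formulas. We then solve a perturbed Hermitian–Einstein equation for Kähler classes tending to $\alpha$, and obtain compactness by a variant of the destabilizing argument of [UY, S88] (Section 6). The rate of decay of the curvature confines the extra growth of the limit to $N_\alpha$ (Section 7).

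## 3 Preliminaries

### 3.1 Some identities

Put $g(h)=\frac{\sqrt{-1}}{2\pi q}G(h)^{1,1}$, so that $\operatorname{Tr}g(h)$ is the Chern form $c_1(h)$. For a bundle-valued $1$-form $B$ with $(1,0)$-part $B'$ and $(0,1)$-part $B''$, put
$$B^\star=B'^\dagger-B''^\dagger,\qquad \langle B\rangle=\tfrac{\sqrt{-1}}{2\pi q}\operatorname{Tr}(B\wedge B^\star)^{1,1}\ge0 .$$
Up to a constant, $\langle B\rangle$ is the Hermitian form $\xi\mapsto|B(\xi)|^2+|B(\bar\xi)|^2$. The identities below are standard computations; compare [S88, M09]. The first three do not require flatness.

Let $E'$ be an invariant subbundle with induced metric $h'$ and orthogonal projection $\pi$, and put $B=-\mathbb D\pi$. Then $\mathbb D$ is upper triangular with corner $B$, and $\mathbb D^\star$ is lower triangular with corner $B^\star$. Hence
$$G(h')=\pi G(h)\pi-B\wedge B^\star,\qquad R(h')=\pi R(h)\pi+B''\wedge B''^\dagger,\tag{3.1}$$
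$$c_1(h')=\operatorname{Tr}(\pi g(h))-\langle\mathbb D\pi\rangle.\tag{3.2}$$
If $\mathbb Dv=0$, then $\vartheta v=-\lambda\delta'v$, and (2.2) gives
$$dd^c|v|^2=\langle\delta'v+\vartheta^\dagger v\rangle-h(g(h)v,v).\tag{3.3}$$

Let $h_2=h_1e^u$, and let $x_1\le\dots\le x_r$ be the eigenvalues of $u$. We have $G(h_2)=G(h_1)+\mathbb D(e^{-u}\mathbb D^\star_{h_1}e^u)$. For a smooth function $F$ with $F'=f$, taking the trace against $f(u)$ gives
$$dd^c\operatorname{Tr}F(u)=\mathcal E_f(u)+\operatorname{Tr}\bigl(f(u)(g(h_1)-g(h_2))\bigr),\tag{3.4}$$
$$\mathcal E_f(u)=\sum_{a,b}\frac{f(x_a)-f(x_b)}{x_a-x_b}\cdot\frac{e^{x_a-x_b}-1}{x_a-x_b}\,\bigl\langle(\mathbb Du)_{ab}\bigr\rangle .$$
Here we use an $h_1$-orthonormal eigenbasis, and the entry $ab$ maps the $b$-th vector to the $a$-th. If $f$ is non-decreasing, then $\mathcal E_f\ge0$.

For a Kähler form $\omega_*$ with contraction $\Lambda$, we have
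$$n(n-1)\operatorname{Tr}(G^2)\wedge\omega_*^{n-2}=(|G|^2-|\Lambda G|^2)\,\omega_*^n.\tag{3.5}$$
Finally, flatness gives $\vartheta^2=-\lambda\delta'\vartheta$. Expanding (2.2), we get in bidegree $(2,2)$
$$\operatorname{Tr}G^2-q^2\operatorname{Tr}R^2=2q\,\bar\partial\operatorname{Tr}(\delta'\vartheta\wedge\vartheta^\dagger).\tag{3.6}$$

### 3.2 Regularity and the perturbed equation

The next two lemmas adapt known results [BS, Do, UY, ZZZ]. We include proofs to cover all $\lambda$.

**Lemma 3.1.** *Fix a $\lambda$-flat bundle on a ball.*

1. *Consider solutions of $\Lambda g(h)=\Phi(x,h)$, where the Kähler form and $\Phi$ vary in a $C^\infty$-compact family. If $h^{\pm1}$ are uniformly bounded, the solutions are bounded in $C^\infty_{\rm loc}$.*
2. *A pluri-harmonic metric defined off a proper analytic subset, with $h^{\pm1}$ bounded, extends smoothly.*

*Proof.* In a holomorphic frame the equation has the form $\Delta h=Q(x,h,dh)$, with $Q$ at most quadratic in $dh$.

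We begin with an observation. Suppose that $h^{\pm1}$ are bounded and that $h(v,v)$ and $h^{-1}(w,w)$ are subharmonic for all constant $v,w$. The averages of $h$ over balls shrinking to a point have a limit $\bar h$, and $\limsup h\le\bar h$ at that point. Thus $h\to\bar h$ in mean, so the averages of $h^{-1}$ tend to $\bar h^{-1}$. Hence also $\limsup h^{-1}\le\bar h^{-1}$, and $h$ is continuous. If the domain is $\mathbb C^n$, the same argument with growing balls shows that $h$ is constant.

(1) If the interior gradient bound fails, rescale around maxima of $|dh|$ times the distance to the boundary of a smaller ball. By $W^{2,p}$-estimates we obtain a non-constant solution of $\Lambda g(h)=0$ on $\mathbb C^n$ for $\mathbb D=\bar\partial+\lambda\partial$, with $h^{\pm1}$ bounded. This contradicts (3.3) and the observation. Schauder estimates bound the higher derivatives.

(2) For $\lambda\ne0$, use a flat frame and (3.3). For $\lambda=0$, the curvature $R(h)$ is bounded, so subharmonicity holds after multiplication by $e^{C|z|^2}$. Bounded subharmonic functions extend across analytic sets, so $h$ extends continuously. The inequality $\Delta\operatorname{Tr}h\ge c|dh|^2-C$ gives $h\in W^{1,2}_{\rm loc}$. Analytic sets have capacity zero, so $h$ is a weak solution. Continuous weak solutions of such systems are smooth [Gi]. ∎

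**Lemma 3.2.** *On any Kähler manifold, suppose that $K=\Lambda g(h_0)-c$ is bounded, where $c\in\mathbb R$. For each $\epsilon>0$ there is a smooth metric $h=h_0e^u$ with*
$$\Lambda g(h)=c-\epsilon u,\qquad \epsilon|u|\le\sup|K|.$$

*Proof.* On a relatively compact smooth domain, consider the Dirichlet problems
$$e^{u/2}\bigl(\Lambda g(h_0e^u)-c\bigr)e^{-u/2}+\epsilon u=(1-s)K,\qquad u|_{\partial}=0,\qquad 0\le s\le1 .$$
Formula (3.4) with $F=x^2/2$ and the maximum principle give $\epsilon|u|\le s\sup|K|$. Taking $F=\sqrt{\delta+x^2}$ and letting $\delta\to0$, a barrier gives $|u|\le C\operatorname{dist}(\cdot,\partial)$. A rescaled limit at the boundary would therefore have $u=0$, so the gradient bound of Lemma 3.1 holds up to the boundary.

At $s=0$ the only solution is $u=0$. It is non-degenerate, since the linearization has quadratic form $\int(\Lambda\langle\mathbb D\dot u\rangle+\epsilon|\dot u|^2)$. The Leray–Schauder degree gives a solution at $s=1$. Now exhaust the manifold and apply Lemma 3.1. ∎

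### 3.3 Currents

We use two classical extension results [De]. A plurisubharmonic function defined off $H$ and bounded above by $C\tau$ extends across $H$. Next, let $S$ be a closed positive current of finite mass on the complement of an analytic subset of $X$. By the Skoda–El Mir theorem, its extension by zero is closed. We write $\{S\}$ for the class of this extension.

## 4 Initial metrics

### 4.1 Statement

Let $(\mathcal P_*\mathcal V,\mathbb D)$ be any good filtered $\lambda$-flat bundle.

**Proposition 4.1.** *There are a log-adapted metric $h_0$ and a Kähler form $\Omega=\omega+dd^c\varphi$ on $X\setminus H$ such that:*

- *$\varphi=O(\tau)$, $\Omega\ge\omega_P/2$, and $\int\tau^p\Omega^n<\infty$ for all $p$.*
- *$G(h_0)$ and $R(h_0)$ are bounded with respect to $h_0$ and $\Omega$.*

### 4.2 Local generators

We work on a root chart centered at $P$, with coordinates again called $z$. Put $t_i=-\log|z_i|^2$. Let $\mathcal P_*\mathcal W$ be the pull back of the *dual* of $\mathcal P_*\mathcal V$, with good set $\mathcal I$. Write $\mathfrak a\sim_i\mathfrak a'$ if $\mathfrak a-\mathfrak a'$ has no pole along $z_i=0$.

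**Lemma 4.2** (cf. [M11, Section 2.4]). *For a $\sim_i$-class $J$, the projection $\hat\pi_J=\sum_{\mathfrak a\in J}\hat\pi_{\mathfrak a}$ is convergent modulo every power of $z_i$, on each lattice $\mathcal P_b\mathcal W$.*

*Proof.* The projection $\hat\pi_{\mathcal I}=1$ has this property. Suppose that $\hat\pi_J$ has it, where $J$ is a union of several classes. Let $z^{-m}$ be the largest pole of a difference in $J$, so that $m_i>0$. Fix $\mathfrak a_0\in J$, and put $c_{\mathfrak a}=(z^m(\mathfrak a-\mathfrak a_0))(P)$. The operator
$$z^m\bigl(\mathbb D(z_i\partial_i)-z_i\partial_i\mathfrak a_0\bigr)\hat\pi_J$$
induces an endomorphism of $\mathcal P_b\mathcal W_P/z_i^M$, a finite free module over the convergent power series in the other variables. Its only eigenvalue at $P$ on the summand $\mathfrak a\in J$ is $-m_ic_{\mathfrak a}$. By Hensel's lemma its spectral projections converge. Thus the property passes to the level sets of $c_{\mathfrak a}$ in $J$. These are smaller unions of classes, and we repeat. ∎

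Let $b\in\mathbb R^\ell$ be a tuple of weights and $k\in\{1,\dots,r\}^\ell$. For $w\in\mathcal P_b\mathcal W$, let $[w]_i$ be its class in the graded piece of weight $b_i$ along $z_i=0$. Let $\mathsf N_i$ be the nilpotent part of $\operatorname{Res}_i$. Define a coherent sheaf and a function by
$$\mathcal W_{b,k}=\{w\in\mathcal P_b\mathcal W:\ \mathsf N_i^{k_i}[w]_i=0\ \text{for all } i\},\qquad m_{b,k}=\prod_i|z_i|^{-b_i}t_i^{k_i}.$$

Let $m_0$ bound all pole orders in $\mathcal I$, and put $M=2m_0+2$. A *label* is a tuple $\mu=(b,k,\mathfrak a,\rho)$, where $\mathfrak a\in\mathcal I$ and $\rho_i$ is an eigenvalue of $\operatorname{Res}_i$ in weight $b_i$. Put $\eta_\mu=d\mathfrak a+\sum\rho_i\,dz_i/z_i$. Let $W_\mu\subset\mathcal P_b\mathcal W_P$ be defined by the following conditions for all $i$:
$$(\operatorname{Res}_i-\rho_i)^{k_i}[w]_i=0,\qquad \hat\pi_{\mathfrak a'}w\in z_i^M\,\widehat{\mathcal P_b\mathcal W}\quad\text{if }\mathfrak a'\not\sim_i\mathfrak a.\tag{4.1}$$

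**Lemma 4.3.**

1. *We have $(\mathcal W_{b,k})_P=\sum_{\mathfrak a,\rho}W_{(b,k,\mathfrak a,\rho)}$.*
2. *Let $w\in W_\mu$, and let $\xi$ be one of $z_p\partial_p$ $(p\le\ell)$ or $\partial_p$ $(p>\ell)$. Then $(\mathbb D-\eta_\mu)(\xi)w$ is a sum of elements of modules $W_{(b',k',\mathfrak a',\rho')}$ for which each index $i$ has one of these types:*
   - *(a) $\mathfrak a'\sim_i\mathfrak a$, $b_i'=b_i$ and $\rho_i'=\rho_i$. Moreover $k_i'=k_i-1$ if $\xi=z_i\partial_i$, and $k'_i=k_i$ otherwise.*
   - *(b) $\mathfrak a'\sim_i\mathfrak a$ and $b_i'<b_i$.*
   - *(c) $\mathfrak a'\not\sim_i\mathfrak a$ and $b_i'=b_i-M+m_0$.*

*Proof.* By Lemma 4.2, (4.1) is an $\mathcal O_P$-linear system with convergent coefficients. Completion is faithfully flat, so we may prove both claims formally.

On the formal summand $\mathfrak a'$, the operators $D_i=(\mathbb D-d\mathfrak a')(z_i\partial_i)$ commute, and $D_i$ induces $\operatorname{Res}_i$. Let $L$ be a submodule of one of its lattices, stable under all $D_i$. Decompose the finite-dimensional spaces $L/\mathfrak m_P^sL$ into joint generalized eigenspaces and pass to the limit. Since the eigenvalues of $\operatorname{Res}_i$ are constant, Nakayama's lemma gives:

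$(*)$ $L$ is generated by elements $w$ such that each $[w]_i$ lies in a single generalized eigenbundle of $\operatorname{Res}_i$.

Applying $(*)$ to the formal summands of $\mathcal W_{b,k}$ proves (1).

For (2), fix $\mathfrak a'$, and put $w'=\hat\pi_{\mathfrak a'}w$ and $I=\{i:\mathfrak a'\not\sim_i\mathfrak a\}$. Then $w'$ is divisible by $\prod_{i\in I}z_i^M$ and satisfies the first condition of (4.1). The $\mathfrak a'$-component of our section is
$$\Bigl(\mathbb D-d\mathfrak a'-\sum\rho_i\frac{dz_i}{z_i}\Bigr)(\xi)\,w'+\xi(\mathfrak a'-\mathfrak a)\,w' .$$
For $i\in I$ it has weight at most $b_i-M+m_0$. For $i\notin I$ it has weight at most $b_i$, and its class is killed by $(\operatorname{Res}_i-\rho_i)^{k_i}$.

If $\xi=z_i\partial_i$ with $i\notin I$, this exponent drops by one. Indeed, the first operator induces $\operatorname{Res}_i-\rho_i$, and $\xi(\mathfrak a'-\mathfrak a)$ is divisible by $z_i$. When the exponent becomes zero, the weight drops, which is type (b).

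Now apply $(*)$ to the submodule of the lattice of weight $b'$ cut out by the conditions of type (a). Take $k_i'=r$ at the other indices. ∎

### 4.3 Local models

**Lemma 4.4.** *On a small root chart, off $H$, there is a Hermitian holomorphic bundle $(\tilde E,\tilde h)$ with a holomorphic $\lambda$-connection, not necessarily flat, and a connection-preserving embedding $\iota:E\to\tilde E$, such that:*

1. *$G(\tilde h)$ and $R(\tilde h)$ are $\omega_P$-bounded.*
2. *Up to an $\omega_{\log}$-bounded form, $\tilde\vartheta$ is diagonal in an orthogonal frame, and its entries are differentials of irregular values of $\mathcal V$.*
3. *$|\iota v|^2=\sum_{b,k}\sum_w|w(v)|^2/m_{b,k}^2$. Here $b\in(-1,0]^\ell$, and $w$ runs over a finite set of generators of $\mathcal W_{b,k}$.*

*Proof.* Choose generators $w_a$ of all the modules $W_\mu$ with $b\in(-1,0]^\ell$. Write $\eta_a$ and $m_a$ for the corresponding $\eta_\mu$ and $m_{b,k}$. Let $\tilde E^\vee$ have an orthogonal holomorphic frame $(e_a)$ with $|e_a|=m_a$, and map it onto $E^\vee$ by $e_a\mapsto w_a$. After shrinking the chart, (3) follows from Lemma 4.3(1).

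Each module in Lemma 4.3(2) is a monomial $z^d$ times one of the chosen modules, with $d_i=0$ at indices of type (a). Hence
$$\mathbb Dw_a=\eta_aw_a+\sum_cA_{ca}w_c,$$
where $A_{ca}$ is a sum of terms $z^df\,\xi^*$. Here $f$ is holomorphic and $\xi^*$ is the form dual to $\xi$. Define the connection on the $e_a$ by the same formula. It suffices to make the estimates on $\tilde E^\vee$.

The curvature of the diagonal metric is $\omega_P$-bounded. Also $\vartheta=\operatorname{diag}(\phi_a)+A$, where $\phi_a=\eta_a-\lambda\,\partial\log m_a^2$ is $\partial$-closed. Each term of $A$ has $\omega_P$-norm at most
$$C\,|z^d|\,\frac{m_c}{m_a}\,|\xi^*|_{\omega_P}\le C\prod_{\text{type (b)}}|z_i|^{\delta}\prod_{\text{type (c)}}|z_i|^{m_0+1}$$
for some $\delta>0$. Indeed $|dz_p/z_p|_{\omega_P}=O(t_p)$, and in type (a) this factor is cancelled by $k_p'=k_p-1$. For the same term,
$$|\phi_c-\phi_a|_{\omega_P}+\bigl|\partial\log(z^dm_c^2/m_a^2)\bigr|_{\omega_P}\le C\prod_{\text{type (b)}}t_i\prod_{\text{type (c)}}t_i|z_i|^{-m_0}.$$
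Thus $A$, $\delta'A$ and $[\operatorname{diag}(\phi_a),A^\dagger]$ are $\omega_P$-bounded. Now (1) follows from (2.2). Claim (2) follows from $\omega_P\le C\omega_{\log}$. ∎

### 4.4 Proof of Proposition 4.1

Root charts are locally isomorphic over $X$, and the sheaves $\mathcal W_{b,k}$ are intrinsic. By Lemma 4.4(3), the metrics $\iota^*\tilde h$ from different charts or sheets are therefore mutually bounded near each point of an overlap, including points of $H$. They are log-adapted, because $\mathcal W_{b,k}\subset\mathcal P_b\mathcal W$ with equality for $k=(r,\dots,r)$.

Take a finite cover by such neighbourhoods $U$, and functions $\chi_U\in C_c^\infty(U)$ with $\sum\chi_U^2=1$. Set
$$h_0=\sum_U\chi_U^2\sum_{\text{sheets}}\iota^*\tilde h .$$
This gluing is modelled on Demailly's for quasi-plurisubharmonic functions [De92].

On a dense open set, each $\chi_U$ is locally non-zero or locally zero. There $h_0$ is induced by the diagonal embedding of $E$ into $\bigoplus(\tilde E,\chi_U^2\tilde h)$. The forms
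$$\chi_U^2\,\partial\bar\partial\log\chi_U^2=2\chi_U\partial\bar\partial\chi_U-2\partial\chi_U\wedge\bar\partial\chi_U$$
are bounded, and $\iota^*\tilde h\le Ch_0$ on the support of $\chi_U$. So the compressions to $E$ of the ambient $G$ and $R$ are $\omega_P$-bounded.

Let $B$ be the second fundamental form, and put $\psi_0=\log(\det h_0/\det h_{\rm st})=O(\tau)$. The form $c_1(h_{\rm st})$ is $\omega_P$-bounded (see the first part of the proof of Lemma 5.3). Hence (3.2) gives $dd^c\psi_0=\langle B\rangle+O(\omega_P)$. For small $c>0$,
$$\Omega:=\omega_P+c\,dd^c\psi_0\ge\tfrac12\omega_P+c\langle B\rangle .$$
Thus $B$ is $\Omega$-bounded. By (3.1) and continuity, so are $G(h_0)$ and $R(h_0)$.

Fix a non-increasing cut-off $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_k=\chi(\tau/k)$. Then $|d\chi_k|+|dd^c\chi_k|\le C/k$ for both $\omega_P$ and $\Omega$. With $S=\Omega^a\wedge\omega_P^{n-1-a}$, integration by parts gives
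$$\int\chi_k\tau^p\,\Omega\wedge S=\int\bigl(\chi_k\tau^p\omega_P+c\,\psi_0\,dd^c(\chi_k\tau^p)\bigr)\wedge S\le C\int\tau^{p+1}\omega_P\wedge S .$$
Induction on $a$ proves the integrability claim. ∎

## 5 Chern–Weil formulas

### 5.1 Statement

Call a Kähler form $\omega_*$ on $X\setminus H$ *admissible* if it is mutually bounded with $\Omega$ and $\omega_*=\gamma+dd^c\varphi_*$, where $\gamma$ is smooth and closed on $X$ and $\varphi_*=O(\tau)$. The forms $\varphi_*\,dd^c\chi_k$ are uniformly bounded and supported in $\{\tau\ge k\}$. Hence every closed $\Omega$-bounded $(d,d)$-form $T$ satisfies
$$\int T\wedge\omega_*^{n-d}=\int T\wedge\gamma^{n-d}.\tag{5.1}$$

**Proposition 5.1.** *Let $\omega_*$ be admissible, and let $h$ be log-adapted with $\Lambda g(h)$ bounded. Then*
$$\int\bigl(|G(h)|^2-|\Lambda G(h)|^2\bigr)\omega_*^n=-8\pi^2q^2n(n-1)\operatorname{ch}_2(\mathcal P_*\mathcal V)[\gamma]^{n-2}.$$
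*The same holds for the trace-free part of $G(h)$, with $\operatorname{ch}_2-c_1^2/2r$ in place of $\operatorname{ch}_2$.*

### 5.2 Proof of Proposition 5.1

**Lemma 5.2.** *Let $h_1,h_2$ be log-adapted, with $g(h_1)$ and $\Lambda g(h_2)$ bounded. Then*
$$\lim_{k\to\infty}\int\chi_k\bigl(\operatorname{Tr}G(h_2)^2-\operatorname{Tr}G(h_1)^2\bigr)\wedge\omega_*^{n-2}=0 .$$

*Proof.* Write $h_2=h_1e^u$, and put $\mathcal E=\mathcal E_f$ for $f(x)=x$. Integrate (3.4) against $\chi_k$. Since $|u|+|u|^2|dd^c\chi_k|\le C\tau$, we find that $\mathcal E(u)$ is integrable.

The Bianchi identities give $\frac d{ds}\operatorname{Tr}G(h_1e^{su})^2=-2q\,\partial\bar\partial\operatorname{Tr}(uG(h_1e^{su}))$. By (3.4), the $(2,2)$-part of the difference in the lemma is a constant multiple of $dd^c\Gamma$, where
$$\Gamma=\operatorname{Tr}(u\,g(h_1))+\int_0^1s^{-1}\mathcal E(su)\,ds .$$
As $0\le s^{-1}\mathcal E(su)\le\mathcal E(u)$, the form $\Gamma$ is integrable. Move $dd^c$ onto $\chi_k$. ∎

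Taking $\mathbb D=d''$, we may also apply this lemma to $R$.

**Lemma 5.3.** *$R(h_{\rm st})$ is $\omega_P$-bounded, and $\int\operatorname{Tr}R(h_{\rm st})^2\wedge\gamma^{n-2}=-8\pi^2\operatorname{ch}_2(\mathcal P_*\mathcal V)[\gamma]^{n-2}$.*

*Proof.* This is a residue computation; compare [Li]. For a compatible frame of $\mathcal P_0\mathcal V$ on $U$, define $\nabla^s_Uv_a=-s\sum_ib_i(v_a)\frac{dz_i}{z_i}v_a$. Then $\nabla_U^1$ is the Chern connection of the diagonal metric. The differences $\nabla_U^s-\nabla^s_{U'}$ are holomorphic logarithmic forms which preserve the filtration, and their residues vanish on the graded pieces. Such forms are bounded for $\omega_P$ and $h_{\rm st}$, and have holomorphic traces. It follows that $R(h_{\rm st})$ and $\nabla_{h_{\rm st}}-\nabla_U^1$ are bounded.

Glue the $\nabla_U^s$ to a connection $\nabla^s$ with curvature $F_s$. Then $F_s$ is a smooth logarithmic form with the same two properties, so it is bounded and $\operatorname{Tr}F_s^2$ is smooth on $X$. The Chern–Simons form between $\nabla^1$ and $\nabla_{h_{\rm st}}$ is bounded. We may therefore replace $R(h_{\rm st})$ by $F_1$.

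The class of $-\operatorname{Tr}F_s^2/8\pi^2$ is $\operatorname{ch}_2(\mathcal P_0\mathcal V)$ at $s=0$. We have $\frac d{ds}\operatorname{Tr}F_s^2=2d\operatorname{Tr}((\nabla^1-\nabla^0)F_s)$. By the residue formula, the derivative of the class is
$$-\sum_{i,b}b\;\iota_{i*}\Bigl[\tfrac{\sqrt{-1}}{2\pi}\operatorname{Tr}(F_s|{}^i\mathrm{Gr}_b)\Bigr].$$
The residue formula on $H_i$ identifies the bracket with
$$c_1({}^i\mathrm{Gr}_b)-s\,b\,r_{i,b}[H_i]|_{H_i}-s\sum_{C,c}c\,r_{C,b,c}[C].$$
Integration over $s\in[0,1]$ gives (2.1). ∎

**Lemma 5.4.** $\int\bigl(\operatorname{Tr}G(h_0)^2-q^2\operatorname{Tr}R(h_0)^2\bigr)\wedge\omega_*^{n-2}=0$.

*Proof.* By Proposition 4.1 and (2.2), $[\vartheta,\vartheta^\dagger]$ and $\vartheta^2=-\lambda\delta'\vartheta$ are $\Omega$-bounded.

*The case $\lambda\ne0$.* By (3.6), it suffices to bound $\operatorname{Tr}(\vartheta^2\vartheta^\dagger)$. Its coefficients in a unitary coframe are combinations of terms $\operatorname{Tr}([A_1,A_2]A_3)$, where $A_3$ is Hermitian and all three commutators are bounded.

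Diagonalize $A_3$, and split its eigenvalues $y_a$ into clusters at the gaps of length at least $1$. Replacing each $y_a$ by a fixed member $y_a'$ of its cluster changes the trace by a bounded amount. What remains is $\sum(A_1)_{ab}(A_2)_{ba}(y'_a-y'_b)$. In each non-zero term, $|y_a-y_b|\ge1$ and both entries are $O(|y_a-y_b|^{-1})$. So the sum is bounded.

*The case $\lambda=0$.* By (3.6), the integrand is $2\bar\partial\partial\operatorname{Tr}(\theta\wedge\theta^\dagger)\wedge\omega_*^{n-2}$. Let $\zeta_a$ be the eigenvalue $1$-forms of $\theta$. Henrici's inequality [He] states that $0\le|A|^2-\sum|y_a|^2\le C_r|[A,A^*]|$ for a matrix $A$ with eigenvalues $y_a$. Hence $\operatorname{Tr}(\theta\wedge\theta^\dagger)-\sum\zeta_a\wedge\bar\zeta_a$ is bounded. It remains to prove
$$\int dd^c\chi_k\wedge\sum_a\zeta_a\wedge\bar\zeta_a\wedge\omega_*^{n-2}=0 .$$

Resolve a component of the compactified spectral cover. We obtain $p:\Sigma\to X$, with $\Sigma$ compact Kähler, $p^{-1}(H)$ a normal crossing divisor, and a tautological meromorphic form $\zeta$. Near a general point of $p^{-1}(H)$, a ramified covering of $\Sigma$ maps to a root chart. There $\zeta-p^*d\mathfrak a$ is logarithmic for some $\mathfrak a$, by Lemma 4.4(2). So $d\zeta$ is a global logarithmic form, exact off $p^{-1}(H)$.

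On a compact Kähler manifold, logarithmic forms inject into the cohomology of the complement of the divisor ([Del, Section 3.2]; the proof uses only the Kähler property). Thus $d\zeta=0$, and Stokes' theorem on $\Sigma$ proves the claim. ∎

To prove Proposition 5.1, replace $h$ by $h_0$ using Lemma 5.2, then $G$ by $qR$ using Lemma 5.4, and then $h_0$ by $h_{\rm st}$ using Lemma 5.2. Conclude by (5.1), Lemma 5.3 and (3.5). For the trace-free part, subtract $1/r$ times the formula for $\det h$. ∎

### 5.3 Subsheaves

Let $Z\supset H$ be a proper analytic subset of $X$, and put $Y=X\setminus Z$. Let $h$ be log-adapted, with $g(h)$ bounded with respect to $\Omega$. Let $E'\subset E|_Y$ be a saturated invariant coherent subsheaf of rank $p$, with induced metric $h'$. By (3.2), for a suitable $C\ge0$,
$$S=C\Omega-c_1(h')=C\Omega+dd^c\log|e|_h^2$$
is a closed positive current on $Y$. Here $e$ is a local generator of $\det E'\subset\bigwedge^pE$, and it vanishes only in codimension at least two.

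**Lemma 5.5.** *$E'$ extends to a saturated invariant subsheaf $\mathcal V'\subset\mathcal V$ if and only if $S$ has finite mass. In that case $\{S\}=C[\omega]-c_1(\mathcal P_*\mathcal V')$.*

*Proof.* Work on a ball $U$, and write $\Omega=dd^c\tilde\varphi$ with $\tilde\varphi=O(\tau)$.

Suppose that $S$ has finite mass, and let $\phi$ be a plurisubharmonic potential of its extension. Then $\det(h')e^{C\tilde\varphi-\phi}$ is a flat metric on $\det E'$ over $U\setminus Z$. The group $H_1(U\setminus Z,\mathbb Z)$ is generated by meridians of the divisors in $Z$. Multiplying a multivalued flat section by real powers of their equations gives a generator $e$ of moderate growth. So $e$ is meromorphic, and $\mathcal V'=\{v:v\wedge e=0\}$ extends $E'$.

Conversely, let $e$ generate $\det\mathcal P_0\mathcal V'$. Let $b_i$ be the sum, with multiplicity, of the weights of $\mathcal V'$ in $(-1,0]$ along $H_i$. The function
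$$\log|e|_h^2+\sum b_i\log|z_i|^2+C\tilde\varphi$$
is plurisubharmonic off $H$, and it is $O(\tau)$ near general points of $H$. It therefore extends plurisubharmonically, and its $dd^c$ charges no proper analytic set. So it is a potential for the extension of $S$ by zero. This gives both the finiteness and the class. ∎

## 6 Bogomolov–Gieseker inequality

### 6.1 Kähler metrics

Put $\delta_j=2^{-j}$ and $\alpha_j=\alpha+3\delta_j[\omega]$. Let $\gamma_0$ be a smooth form in $\alpha$.

By [De92], there is a Kähler current $\gamma_0+dd^c\psi$ such that $\psi\le-1$ is smooth off a proper analytic set $Z$ and tends to $-\infty$ along $Z$. Adding a small multiple of $\log|\sigma_H|^2$, we arrange that $Z\supset H$ and $\psi\le c\log|\sigma_H|^2$ for some $c>0$. Having scaled $\omega$ at the outset, we may assume $\gamma_0+dd^c\psi\ge\omega$. Put $Y=X\setminus Z$.

**Lemma 6.1.** *There are a Kähler form $\beta$ on $Y$ and admissible forms $\omega_j\ge\delta_j\omega$ in the classes $\alpha_j$ such that:*

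1. *$\omega_j\to\beta$ in $C^\infty_{\rm loc}(Y)$.*
2. *A closed positive $(d,d)$-current $S$ on $Y$ has finite mass if and only if $\int_YS\wedge\beta^{n-d}<\infty$. This integral then equals $\{S\}\alpha^{n-d}$.*

*Proof.* Choose Kähler forms $\gamma_j=\gamma_0+\delta_j\omega+dd^c\phi_j$ on $X$ for $j\ge1$, and put $\psi_j=(1-\delta_j)\phi_j+\delta_j\psi$. Then $\gamma_0+dd^c\psi_j\ge(1-\delta_j)\gamma_j$. For rapidly increasing constants $C_j$, the series in
$$\psi_\infty=\log\sum_je^{\psi_j-C_j}$$
converges in $C^\infty_{\rm loc}(Y)$, and $\psi_\infty\le-\sqrt{-\psi}$. The form $\beta=\gamma_0+dd^c\psi_\infty$ is Kähler on $Y$. Using a regularized maximum, set
$$\omega_j=\gamma_0+3\delta_j\omega+dd^c\,\widetilde{\max}\bigl(\psi_\infty,\ \phi_j+\delta_j\varphi-C_j'\bigr).$$
Since $\varphi=O(\tau)$, this equals $\gamma_j+\delta_j\Omega+\delta_j\omega$ near $Z$. On any given compact subset of $Y$ it equals $\beta+3\delta_j\omega$ once $C_j'$ is large. This gives admissibility, the lower bound and (1).

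For (2) we compare masses, as in [BEGZ]. Suppose that $\beta'$ and $\beta''=\beta'+dd^cw$ are Kähler on $Y$, with $w\to+\infty$ along $Z$. The form $\beta'+dd^c\widetilde\max(w,C)$ is positive. It equals $\beta'$ on $\{w<C-1\}$ and $\beta''$ outside a compact set. Stokes' theorem and $C\to\infty$ give $\int S\wedge\beta'^{\,n-d}\le\int S\wedge\beta''^{\,n-d}$.

Both $\psi_\infty-\psi_j$ and $\phi_j-\psi_\infty$ tend to $+\infty$ along $Z$. Hence
$$(1-\delta_j)^{n-d}\int_YS\wedge\gamma_j^{n-d}\le\int_YS\wedge\beta^{n-d}\le\int_YS\wedge\gamma_j^{n-d}.$$
Let $j\to\infty$. ∎

Taking $S=[D]\wedge\omega$ shows that $N_\alpha\subset Z$.

By (5.1) and Lemma 6.1, the measures $\omega_j^n$ and $\Omega\wedge\omega_j^{n-1}$ converge pointwise without loss of mass. Therefore
$$\omega_j^n\to\beta^n,\qquad\Omega\wedge\omega_j^{n-1}\to\Omega\wedge\beta^{n-1}\qquad\text{in }L^1.\tag{6.1}$$
Let $\Lambda_j$ be the contraction with $\omega_j$. We have $\delta_j\Lambda_j\omega\le n$, and $\delta_j\Lambda_j\omega\to0$ on $Y$. Since $\omega\le C\Omega$, (6.1) gives
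$$\delta_j\int(\Lambda_j\omega)^2\,\omega_j^n\longrightarrow0.\tag{6.2}$$

### 6.2 A consequence of stability

Put $c_j=n\mu_{\alpha_j}(\mathcal P_*\mathcal V)/\alpha_j^n$ and $K_j=\Lambda_jg(h_0)-c_j$. Each $K_j$ is bounded. By (5.1) and Lemma 5.5, $\int\operatorname{Tr}K_j\,\omega_j^n=0$. By (6.1), $K_j\omega_j^n$ converges in $L^1$.

Lemma 3.2 provides metrics $h_{j,\epsilon}=h_0e^{u_{j,\epsilon}}$, with $u_{j,\epsilon}$ bounded, such that
$$\Lambda_jg(h_{j,\epsilon})=c_j-\epsilon u_{j,\epsilon}.$$

**Proposition 6.2.** *Suppose that $(\mathcal P_*\mathcal V,\mathbb D)$ is $\mu_\alpha$-stable. There are $j_0$ and real numbers $m_{j,\epsilon}$ such that:*

1. *$|u_{j,\epsilon}-m_{j,\epsilon}|^{1/2}$ is bounded in $L^1_{\rm loc}(Y)$, uniformly in $j\ge j_0$ and $\epsilon$.*
2. *For fixed $j\ge j_0$, as $\epsilon\to0$, we have $\epsilon m_{j,\epsilon}\to0$ and $\epsilon u_{j,\epsilon}\to0$ in $L^2(\omega_j)$.*

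*Proof.* Write $u=u_{j,\epsilon}$, integrate (3.4) against $\chi_k$, and let $k\to\infty$. For $f=1$ we get $\int\operatorname{Tr}u\,\omega_j^n=0$. For non-decreasing $f$ this implies $\int\operatorname{Tr}(f(u)u)\,\omega_j^n\ge0$. Hence
$$\int\Lambda_j\mathcal E_f(u)\,\omega_j^n\le-\int\operatorname{Tr}(f(u)K_j)\,\omega_j^n\le C\sup|f|,\tag{6.3}$$
with $C$ independent of $j$ and $\epsilon$.

Let $m_a$ be the median of the eigenvalue $x_a$ on a fixed ball in $Y$. The eigenvalues are locally Lipschitz, and $f'(x_a)|dx_a|^2\le C\Lambda_j\mathcal E_f$ almost everywhere. Take $f'(x)=(1+(x-m_a)^2)^{-3/4}$, and apply the Poincaré inequality to $\int_{m_a}^{x_a}\sqrt{f'}$. We obtain a uniform $L^1_{\rm loc}(Y)$-bound for $|x_a-m_a|^{1/2}$. For (1), it remains to bound $m_r-m_1$ when $j$ is large.

Suppose there is no such bound. Then, along a sequence $(j,\epsilon)$ with $j\to\infty$, there is a fixed $0<p<r$ such that $L=(m_{p+1}-m_p)/4\to\infty$. Put $y=(m_p+m_{p+1})/2$. Choose a smooth $f$ with $0\le f'\le1/L$, equal to $-1$ below $y-L$ and to $0$ above $y+L$. Set $\pi_j=-f(u)$.

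Since $|f(x)-f(x')|\le\min(1,|x-x'|/L)$, the formula for $\mathcal E_f$ gives
$$\mathcal E_f(u)\ge(1-e^{-L})\langle\mathbb D\pi_j\rangle .$$
On the set where $x_p<y-L$ and $x_{p+1}>y+L$, the endomorphism $\pi_j$ is a projection of rank $p$, and
$$\mathcal E_f(u)\ge(e^{2L}-1)\bigl\langle(1-\pi_j)\mathbb D\pi_j\bigr\rangle .$$
The measure of the complement of this set tends to zero locally on $Y$.

By (6.3), a subsequence of $\pi_j$ converges almost everywhere and weakly in $W^{1,2}_{\rm loc}$. The limit is an orthogonal projection $\pi$ of rank $p$ with $(1-\pi)\mathbb D\pi=0$. The $L^1$-convergence of $K_j\omega_j^n$ lets us pass to the limit in (6.3):
$$\int_Y\bigl(\operatorname{Tr}(\pi g(h_0))-\langle\mathbb D\pi\rangle\bigr)\wedge\beta^{n-1}\ge p\,\mu_\alpha(\mathcal P_*\mathcal V).$$

By the regularity theorem of [UY], a $W^{1,2}_{\rm loc}$ projection with $(1-\pi)d''\pi=0$ defines a saturated coherent subsheaf. Our subsheaf $E'\subset E|_Y$ is $\mathbb D$-invariant. By (3.2) and Lemmas 6.1 and 5.5, it extends to some $\mathcal V'$, and the left side above is $c_1(\mathcal P_*\mathcal V')\alpha^{n-1}$. This contradicts stability. Thus (1) holds with $m_{j,\epsilon}=m_1$.

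For fixed $j$, we have $|\epsilon u|\le\sup|K_j|$. By (1), $\epsilon m_{j,\epsilon}$ is bounded and $\epsilon(u-m_{j,\epsilon})\to0$ in measure, hence in $L^2$. Now $\int\operatorname{Tr}u\,\omega_j^n=0$ gives (2). ∎

### 6.3 Proof of Theorem 2.2(1)

In the stable case, apply the trace-free form of Proposition 5.1 to $h_{j,\epsilon}$. Let $\epsilon\to0$ using Proposition 6.2(2), and then let $j\to\infty$.

The Hodge index inequality for $\alpha_j$ passes to the limit. Thus a real $(1,1)$-class $\kappa$ with $\kappa\alpha^{n-1}=0$ satisfies $\kappa^2\alpha^{n-2}\le0$. Apply this to the differences of the classes $c_1/\operatorname{rank}$ of the stable summands to obtain the polystable case.

The summands are again good filtered bundles. This follows from the Krull–Schmidt theorem, applied locally, and from the fact that flat endomorphisms preserve the formal decomposition. ∎

## 7 Existence theorem of pluri-harmonic metrics

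We prove Theorem 2.2(2). By Section 6.3, each stable summand has $\operatorname{ch}_2\cdot\alpha^{n-2}\le0$, so each satisfies (1.1). We may therefore assume stability.

### 7.1 Convergence

By (1.1), both $c_j$ and $\operatorname{ch}_2(\mathcal P_*\mathcal V)\alpha_j^{n-2}$ are $O(\delta_j)$. Choose $\epsilon_j\le\delta_j$ such that $|\epsilon_jm_{j,\epsilon_j}|$ and $\|\epsilon_ju_{j,\epsilon_j}\|_{L^2(\omega_j)}$ are at most $\delta_j$. Put
$$u_j=u_{j,\epsilon_j}-m_{j,\epsilon_j},\qquad h_j=h_0e^{u_j},\qquad v_j=\operatorname{Tr}\sqrt{1+u_j^2}.$$
Proposition 5.1 gives
$$\|G(h_j)\|^2_{L^2(\omega_j)}=O(\delta_j).\tag{7.1}$$

By (3.4), $\Lambda_jdd^cv_j$ is locally uniformly bounded below on $Y$. By Proposition 6.2, $v_j^{1/2}$ is bounded in $L^1_{\rm loc}$. The local maximum principle [GT, Theorem 9.20], with exponent $1/2$, bounds $v_j$ locally uniformly. By Lemma 3.1(1), a subsequence of $h_j$ converges in $C^\infty_{\rm loc}(Y)$ to a metric $h=h_0e^u$. By (7.1), $G(h)=0$.

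### 7.2 Growth of the limit

Put $v=\operatorname{Tr}\sqrt{1+u^2}$. By (3.4), there is a constant $C$ such that
$$S_j=dd^cv_j+C\Omega+C|G(h_j)|\,\omega_j\ge0\qquad\text{on }X\setminus H.$$
Integrate against $\omega\wedge\omega_j^{n-2}$, using the cut-offs $\chi_k$. The first term contributes zero, because $v_j$ is bounded. The second contributes $C[\omega]^2\alpha_j^{n-2}$. The third contributes at most a constant times
$$\|G(h_j)\|_{L^2(\omega_j)}\,\|\Lambda_j\omega\|_{L^2(\omega_j)},$$
which tends to zero by (7.1) and (6.2). By Fatou's lemma, $S=dd^cv+C\Omega\ge0$ satisfies
$$\int_YS\wedge\omega\wedge\beta^{n-2}\le C[\omega]^2\alpha^{n-2}.\tag{7.2}$$
By Lemma 6.1, $S$ has finite mass.

Let $\phi$ be a local potential of the extension of $S$, and write $\Omega=dd^c\tilde\varphi$ as before. The function $\phi-v-C\tilde\varphi$ is pluriharmonic off $Z$ and bounded above by a multiple of $\tau$. It extends plurisubharmonically. Its $dd^c$ is then $\sum\nu_D[D]$, where $\nu_D\ge0$ and $D$ runs over the divisors in $Z$. Consequently,
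$$\{S\}=C[\omega]+\sum\nu_D[D],$$
and $v+C\varphi+\sum\nu_D\log|\sigma_D|^2$ is quasi-plurisubharmonic on $X$, hence bounded above.

By Lemma 6.1 and (7.2), $\sum\nu_D[D][\omega]\alpha^{n-2}\le0$. So $\nu_D=0$ unless $D\subset N_\alpha$. As $|u|\le v$, this proves the growth estimate. By Lemma 3.1(2), $h$ extends to $X\setminus(H\cup N_\alpha)$.

### 7.3 Goodness of the limit

Work on a root chart centered at a point $P$ over $H\setminus N_\alpha$, with norms of forms taken for $\omega_{\log}$. Let $\mathcal I$ now be the good set of $\mathcal V$, and let $\iota$ be as in Lemma 4.4. By Section 7.2, $e^{-C\tau}|w|_h\le|\iota w|\le e^{C\tau}|w|_h$ for $w\in E$.

Apply (3.3) to the flat section $\iota$ of $\operatorname{Hom}(E,\tilde E)$, and integrate against a cut-off function. This gives $\int_Q|\delta'\iota|^2\le e^{C\tau}$ on $\omega_{\log}$-balls $Q$ of a fixed small radius, with $\tau$ evaluated at the center. We have $\tilde\vartheta\iota-\iota\vartheta=-\lambda\delta'\iota$. By Lemma 4.4(2), every eigenvalue $\zeta$ of $\vartheta=q\theta$ therefore satisfies
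$$\min_{\mathfrak a\in\mathcal I}|\zeta-d\mathfrak a|\le e^{C\tau}(1+|\delta'\iota|).$$

The characteristic coefficients of $\vartheta$ are holomorphic off $H$. These estimates and the mean value inequality show that they are meromorphic. Near a general point of $\{z_i=0\}$, each branch $\zeta$ is thus meromorphic in a root of $z_i$. A pole in every $\zeta-d\mathfrak a$ would contradict the estimates. We obtain:

$(**)$ Near general points of $H$, each eigenvalue of $\vartheta$ differs from some $d\mathfrak a$, $\mathfrak a\in\mathcal I$, by a bounded form.

We deduce the required decomposition by induction on $|\mathcal I|$. If $\mathcal I=\{\mathfrak a\}$, the characteristic coefficients of $\vartheta-d\mathfrak a$, in the logarithmic coframe, are holomorphic in codimension one. They are therefore holomorphic, and the eigenvalues are bounded.

Otherwise, let $z^{-m}$ be the largest pole of a difference in $\mathcal I$. Choose $i$ with $m_i>0$, and define $\mathfrak a_0$ and $c_{\mathfrak a}$ as in Lemma 4.2. By $(**)$, the characteristic polynomial of $z^m(\vartheta-d\mathfrak a_0)(z_i\partial_i)$ is holomorphic, and its roots at $P$ are among the numbers $-m_ic_{\mathfrak a}$. Near $P$, the Higgs bundle splits according to these roots.

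Each summand satisfies $(**)$ for the corresponding level set of $c_{\mathfrak a}$. Along $z_j=0$ with $m_j>0$, this follows from the splitting. If $m_j=0$, no difference in $\mathcal I$ has a pole along $z_j=0$, so any element of the level set will do. The level sets are smaller good sets, which completes the induction.

Thus $h$ is good wild, with irregular values in $q^{-1}\mathcal I$. Theorem 2.2 is proved. ∎

## 8 The equivalence

### 8.1 Filtered bundles associated with harmonic bundles

Let $(E,\mathbb D,h)$ be good wild. By Theorem 2.1, Sections 4 and 5 apply to $\mathcal P_*\mathcal V=\mathcal P^h_*E$ and $h$. Proposition 5.1 gives $\operatorname{ch}_2(\mathcal P_*\mathcal V)\alpha_j^{n-2}=0$ for all $j$, and hence the same for $\alpha$.

Let $\mathcal V'$ be a saturated invariant subsheaf. Lemma 5.5 with $C=0$ shows that $\langle\mathbb D\pi\rangle$ represents $-c_1(\mathcal P_*\mathcal V')$. In particular $c_1(\mathcal P_*\mathcal V)=0$. By Lemma 6.1,
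$$c_1(\mathcal P_*\mathcal V')\alpha^{n-1}=-\int_Y\langle\mathbb D\pi\rangle\wedge\beta^{n-1}\le0 .$$
If equality holds, $\pi$ is flat and bounded. It then extends over $X\setminus H$ and splits both the harmonic bundle and its prolongation. Induction on the rank proves polystability.

Let $f\ne0$ be a morphism between the prolongations of two good wild harmonic bundles. By (3.2), $\log|f|^2$ is plurisubharmonic, and it is bounded above by $C\tau$. It therefore extends to $X$ and is constant. By (3.3), $\mathbb D^\star f=0$, so $f$ is a morphism of harmonic bundles. Conversely, such a morphism has constant norm and preserves growth orders.

Thus prolongation is fully faithful. If $N_\alpha=\varnothing$, it is essentially surjective by Theorem 2.2.

### 8.2 Necessity of the condition on $\alpha$

Let $D$ be a prime divisor in $N_\alpha$. For any real $(1,1)$-class $\kappa$, the classes $C[\omega]\pm\kappa$ are Kähler for large $C$, so they pair non-negatively with $[D]\alpha^{n-2}$. Hence $[D]\kappa\,\alpha^{n-2}=0$. In particular,
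$$[D]\alpha^{n-1}=[D]^2\alpha^{n-2}=0 .$$

If $D\subset H$, equip $(\mathcal O_X(*H),\lambda d)$ with the filtration in which the section $1$ has weight $-1/2$ along $D$ and weight $0$ along the other components. If $D\not\subset H$ and $\lambda=0$, take $\mathcal O_X(D)(*H)$ with weights $0$ and zero Higgs field.

In either case we obtain a good filtered bundle of rank one which is stable and satisfies (1.1). Its first Chern class is a non-zero multiple of $[D]$. By Section 8.1 it does not come from a harmonic bundle. This completes the proof of Theorem 1.1. ∎

**Remark 8.1.** The line bundle of the exceptional divisor on the blow-up of $\mathbb P^3$ is used in [Ji] to show that polystability is not open in the polarization. In rank one, the role of $N_\alpha$ reflects the equality case of the Hodge index theorem; compare the result of Hu and Xiao recalled in [Hu, Theorem 4.25].
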